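\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\sM}{\mathscr M}
\newcommand{\sT}{\mathscr T}
\newcommand{\eps}{\epsilon}
\newcommand{\OP}{O_{\P}}
\newcommand{\oP}{o_{\P}}
\newcommand{\LE}{\mathrm{LE}}
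\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\diam}{diam}

\title[Scaling limits of random spanning trees in random environment]{Scaling limits of random spanning trees in random environment: from the Brownian tree to the minimum spanning tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The random spanning tree in random environment (RSTRE) on the complete graph $K_n$ is a Gibbs measure that gives the uniform spanning tree at inverse temperature $\beta=0$ and the minimum spanning tree (MST) at $\beta=\infty$. We show that the passage between the scaling limits of these two trees takes place exactly at the scale $\beta\asymp n^{4/3}$, and we construct the limits that appear there.

If $\beta\sim\lambda n^{4/3}$, then the RSTRE rescaled by $n^{-1/3}$ converges in the Gromov--Hausdorff--Prokhorov topology to a random real tree $\sM_\lambda$. For $\beta\gg n^{4/3}$ the limit is that of the MST, while for all $n\ll\beta\ll n^{4/3}$ the RSTRE rescaled by $\sqrt\beta/(2n)$ converges to the Brownian continuum random tree. Every $\sM_\lambda$ has covering exponent $3$, and after rescaling these trees form a continuous path from the Brownian tree to the limit of the MST.

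Below the critical scale our main tool is an exact identity: conditionally on a complex Gaussian free field of the environment, the averaged RSTRE is the weighted uniform spanning tree of a dense network.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{uniform spanning tree} (UST) and the \emph{minimum spanning tree} (MST) of the complete graph have different scaling limits. The \emph{random spanning tree in random environment} (RSTRE) joins the two models through an inverse temperature $\beta$. In this paper we determine where and how its scaling limit changes from one to the other.

\subsection{Uniform and minimum spanning trees}

We regard a finite tree as a measured metric space, with the graph distance and the uniform probability measure. We write $aX$ for the space $X$ with distances multiplied by $a$, and $\Rightarrow$ for convergence in law in the Gromov--Hausdorff--Prokhorov (GHP) topology.

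Aldous \cite{Ald91,Ald93} showed that the UST of $K_n$, rescaled by $n^{-1/2}$, converges to the \emph{Brownian continuum random tree} (CRT) $\sT$. This fixes our normalization of $\sT$. The same limit arises on many high-dimensional graphs \cite{PR05,ANS24,AS24}. The MST of $K_n$ has diameter of order $n^{1/3}$ \cite{ABR09}. Addario-Berry, Broutin, Goldschmidt and Miermont \cite{ABGM17} proved that, rescaled by $n^{-1/3}$, it converges to a real tree of Minkowski dimension $3$, whereas $\sT$ has dimension $2$.

\subsection{Definition of the RSTRE}

Let $(\omega_e)$ be i.i.d.\ uniform variables on $[0,1]$, indexed by the edges of $K_n$, and let $\beta=\beta(n)\ge0$. Given $\omega$, the RSTRE $\cT=\cT_{n,\beta}$ equals the spanning tree $T$ with probability proportional to $\exp(-\beta\sum_{e\in T}\omega_e)$. It is thus the weighted UST for conductances $w_e\propto e^{-\beta\omega_e}$. All our results concern the \emph{averaged law}, under which $\omega$ is also random.

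This model was introduced by Makowiec, Salvi and Sun \cite{MSS24} and independently by K\'usz \cite{K24}. Our starting point is the thesis \cite{Mak25}. The diameter is known to be of order $n^{1/2}$ for $\beta\le cn/\log n$ and of order $n^{1/3}$ for $\beta\ge n^{4/3}\log n$ \cite{MSS24,K24}. For $\beta=n^{1+\gamma}$ with $0<\gamma<1/3$, it is conjectured in \cite[Conjecture 1.3]{MSS24} to be $n^{(1-\gamma)/2+o(1)}$. The local limit changes already at $\beta=n^{1+o(1)}$ \cite{Mak24,K25}. These works identify the scaling limit in two extreme cases: for fixed $\beta$ it is $\sT$ \cite[Proposition 1.2]{MSS24}, and for $\beta\gg n^2\log n$ the RSTRE equals the MST with high probability \cite{K24}.

\subsection{Main results}

Our first theorem gives the scaling limit for all $\beta\gg n$.

\begin{theorem}\label{T:main}
There are random compact measured real trees $\sM_\lambda$, $0<\lambda\le\infty$, where $\sM_\infty$ is the scaling limit of the MST, such that the following holds.
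\begin{enumerate}[\rm(i)]
\item If $\beta n^{-4/3}\to\lambda\in(0,\infty]$, then $n^{-1/3}\,\cT_{n,\beta}\Rightarrow\sM_\lambda$.
\item If $n\ll\beta\ll n^{4/3}$, then $\dfrac{\sqrt\beta}{2n}\,\cT_{n,\beta}\Rightarrow\sT$.
\end{enumerate}
\end{theorem}

The tree $\sM_\lambda$ is constructed in Section \ref{S:window} by breaking the cycles of the continuum random graph at positive temperature. The second theorem says that this family interpolates between the two classical limits. Let $\cN(X,\delta)$ be the least number of balls of radius $\delta$ that cover $X$.

\begin{theorem}\label{T:family}
The law of $\sM_\lambda$ is continuous in $\lambda\in(0,\infty]$, and
\[
\frac{\sqrt\lambda}{2}\,\sM_\lambda\Rightarrow\sT\qquad\text{as }\lambda\to0 .
\]
For every $\lambda\in(0,\infty]$ we have $\log\cN(\sM_\lambda,\delta)/\log(1/\delta)\to3$ in probability as $\delta\to0$.
\end{theorem}

\begin{remark}
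By the last statement, each $\sM_\lambda$ is singular with respect to every multiple of $\sT$. Among sequences $\beta\gg n$, the condition $\beta\ll n^{4/3}$ is therefore necessary and sufficient for a Brownian limit. It also follows that for small $\lambda$ the tree $\sM_\lambda$ is not distributed as a multiple of $\sM_\infty$, since otherwise $\sT$ would be.
\end{remark}

\begin{remark}
The case $\lambda=\infty$ answers the high disorder part of \cite[Question 5]{MSS24}. Since the diameter is GHP-continuous, Theorem \ref{T:main} also gives the limit law of the diameter throughout the intermediate regime of the conjecture above. We do not treat $\beta=O(n)$.
\end{remark}

\begin{question}
Are the laws of the trees $\sM_\lambda$ pairwise distinct? Are they mutually absolutely continuous? Does Theorem \ref{T:main}(ii) hold for the quenched law?
\end{question}

\subsection{Outline of the paper}

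Section \ref{S:prelim} collects background. Section \ref{S:general} compares $\cT$ with the random graph process. It follows the multiscale scheme of \cite{ABR09}, as adapted in \cite{MSS24,K24}, but without the losses of $\log n$ that would hide the critical window. Section \ref{S:window} proves Theorem \ref{T:main}(i), with the approximation strategy of \cite{ABGM17}.

Part (ii), and with it the limit $\lambda\to0$, is harder, because the random walk on the environment is strongly trapped. In Section \ref{S:field} we adjoin a complex Gaussian free field, whose normalization cancels the partition function of the tree, and then integrate out the environment. Cancelling a determinant in this way is the idea behind the supersymmetric method \cite{PS79}, and Gaussian mixtures over conductances are used for gradient fields in \cite{BK07}. The resulting network contains a part of rank one, which plays the role of the sun vertex of \cite{PR05}. In Section \ref{S:CRT} we use it to write $\cT$ as a $p$-tree \cite{CP00} whose vertices are small trees; related gluing arguments appear in \cite{BBSW,DM25}. Sections \ref{S:resistance} and \ref{S:constant} describe the free field by a cavity argument in the spirit of \cite{AS04}. This leads to a nonlinear integral equation whose explicit solution gives the constant $2$.

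\subsection*{Asymptotic notation}
Throughout, $V=\{1,\dots,n\}$ and
\[
\eps:=n/\beta\to0 .
\]
We write $\P$ for the joint law of all variables, and w.h.p.\ for ``with probability tending to one''. The symbols $\OP$ and $\oP$ mean tightness and convergence to zero in probability. Constants $c,C>0$ may change from line to line.

\section{UST, electric networks and random graphs}\label{S:prelim}

\subsection{UST and electric networks}

We write $R$ for the effective resistance and $\mathsf C=1/R$ for the effective conductance. We use Wilson's algorithm, the Aldous--Broder algorithm, the spatial Markov property, and the Thomson and Dirichlet principles as in \cite{LP16}. The loop erasure of a path $\xi$ is $\LE(\xi)$, and $|\LE(\xi)|$ is its number of vertices. For nonempty $U\subset V$, let $\cF_U$ be the weighted UST of the network with $U$ contracted, viewed as a forest rooted in $U$. We need two monotonicity properties, see \cite[Chapters 4 and 10]{LP16}.
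\begin{enumerate}[(U1)]
\item If a connected subnetwork contains an edge set $A$, then its weighted UST is at least as likely to contain $A$ as that of the whole network.
\item If $U\subset U'$, there is a coupling with $\cF_{U'}\subset\cF_U$. In particular, there is one with $\cF_U\subset\cT$.
\end{enumerate}

\subsection{Random graphs}

Let $G_p$ be the graph of edges with $\omega_e\le p$. Let $\cG_p$ be the $\sigma$-field generated by these edges and their values. The components of $G_p$ are the \emph{$p$-clusters}. We write $B_p(v)$ for the one containing $v$, and $\cC(p)$ for the largest, with ties broken by the least label. In the following standard facts we assume $\eta^3n\to\infty$. See \cite{JLR00,vdH17}, and also \cite{BCHSS} for (R1), \cite{Luc91,BR17} for (R3), and \cite{RW10} for (R4).
\begin{enumerate}[(R1)]
\item For all $p$ and $k$, we have $\P(|B_p(1)|\ge k)\le C(k^{-1/2}+(np-1)_+)$ and $\P(2\in B_p(1))\le C\max\{np-1,n^{-1/3}\}^2$.
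\item Let $np=1-\eta$ with $\eta\le1/2$. Then $\P(|B_p(1)|\ge k)\le Ck^{-1/2}e^{-c\eta^2k}$. In particular $\E|B_p(1)|^j\le C_j\eta^{1-2j}$, and w.h.p.\ all clusters have size $O(\eta^{-2}\log(\eta^3n))$. For $1\le k\le\eta^{-2}$, w.h.p.\ the clusters of size at least $k$ have total size $\asymp n/\sqrt k$.
\item Let $np=1+\eta$. There is a constant $\eta_*>0$ such that $\P(|\cC(p)|<\frac32\eta n)\le C/(\eta^3n)$ for $\eta\le\eta_*$. If $\eta\to0$, then w.h.p.\ $\cC(p)$ has $(2+o(1))\eta n$ vertices, surplus $O(\eta^3n)$, and a $2$-core of size $(2+o(1))\eta^2n$.
\item Let $np=1+\eta$ with $\eta=O(\log n)$. W.h.p.\ $\cC(p)$ has diameter $O(\log(\eta^3n)/(\eta\wedge1))$, and all other clusters have size $O(\log(\eta^3n)/(\eta^2\wedge\eta))$.
\end{enumerate}

Let $\ell(G)$ be the largest number of vertices on a self-avoiding path in a graph $G$.

\begin{lemma}\label{L:paths}
If $np=1-\eta$ with $0<\eta\le1/2$, then for $r\ge1$
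\[
\P\big(\ell(B_p(1))\ge r/\eta\big)\le C\eta e^{-cr},\qquad \P\big(\ell(G_p)\ge r/\eta\big)\le C\eta^3ne^{-cr}.
\]
\end{lemma}

\begin{proof}
Let $q_k$ be the probability that a self-avoiding path with $k$ edges starts at $1$. Harris' inequality gives $q_k\le1-(1-pq_{k-1})^n$. Hence $q_k$ is at most the probability that a $\mathrm{Bin}(n,p)$ branching process survives $k$ generations, which is at most $Ck^{-1}e^{-c\eta k}$. If $B_p(1)$ contains a path with $2k$ edges, then one with $k$ edges starts at $1$. This gives the first bound. A path with $3k$ edges contains $k$ vertices from which two disjoint paths with $k$ edges start. By the BK inequality, it exists with probability at most $nq_k^2/k$.
\end{proof}

\begin{lemma}\label{L:complement}
Let $p\le q$, and let $Z$ be either $\cC(p)$ or the union of the $p$-clusters of size at least $k$. Given $Z$, the graph induced by $G_q$ on $V\setminus Z$ is stochastically dominated by the random graph with $n-|Z|$ vertices and parameter $q$.
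\end{lemma}

\begin{proof}
The edges in $V\setminus Z$ are conditioned on a decreasing event of $G_p$. Apply Harris' inequality.
\end{proof}

\section{Coupling to the random graph process}\label{S:general}

\subsection{Gap in edge weights}

The next lemma sharpens \cite[Lemma 4.3]{MSS24}. What matters is that its prefactor stays bounded in the critical window.

\begin{lemma}\label{L:gap}
Let $p<q$ and $\eta=\max\{nq-1,\eps,n^{-1/3}\}$. With probability at least $1-C(\eta^3n)^2e^{-\beta(q-p)}$, any two vertices of the same $p$-cluster are joined in $\cT$ by a path contained in $G_q$.
\end{lemma}

\begin{proof}
If the conclusion fails, it fails for the endpoints of some edge $f\in G_p$. Let $e$ be the edge with the largest $\omega_e$ on the path of $\cT$ between them. Then $\omega_e>q$, and $e$ and $f$ lie on a cycle of $G_{\omega_e}$. Given $\omega$, the map $T\mapsto T-e+f$ is injective on trees whose path between the endpoints of $f$ uses $e$. These trees therefore have total probability at most $e^{-\beta(\omega_e-\omega_f)}$.

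Given $\omega_f$ and $\omega_e=r$, the BK inequality and (R1) bound the probability of the cycle by $C(\eta+n(r-q))^4$ if $e$ and $f$ are disjoint. For the $O(n^3)$ adjacent pairs the bound is $C(\eta+n(r-q))^2$, and these contribute less because $n\eta^2\ge1$. The probability of failure is thus at most
\[
Cn^4\int_0^p\!\int_q^1e^{-\beta(r-s)}\big(\eta+n(r-q)\big)^4\,dr\,ds\le Cn^2\eps^2\eta^4e^{-\beta(q-p)}.\qedhere
\]
\end{proof}

\subsection{Connections to a large set}

\begin{lemma}\label{L:explore}
Condition on $\cG_p$. Let $U\subset V$ be nonempty, and suppose that every $p$-cluster not contained in $U$ has at most $|U|/2$ vertices.
\begin{enumerate}[\rm(a)]
\item Let $Y$ be a union of $p$-clusters. The path of $\cF_U$ from a given vertex to $U$ meets more than $k+1$ clusters of $Y$ with probability at most $(1+|U|/(2|Y|))^{-k}$.
\item Partition $U$ into sets $Q$ of size at most $s$, each inside a $p$-cluster. Let $\mu_Q$ be the fraction of vertices whose root in $\cF_U$ lies in $Q$. Then, summing over $p$-clusters $B$,
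\[
\E\sum_Q\mu_Q^2\le\frac C{|U|}\Big(s+\frac1{|U|}\sum_{B\not\subset U}|B|^2\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The edges outside $G_p$, which we call closed, have i.i.d.\ conductances. Run two random walks, one after the other, each until it hits $U$. Fix the trajectories up to a time when the current walk is at $a\notin U$. If it is the second walk, assume that the first did not visit $a$. Let $ab$ and $ac$ be closed edges that have not been crossed, with $c\in U$.

The averaged probability of these trajectories followed by a step to $b$ is $\E[w_{ab}\Psi]$, where $\Psi=\prod_ew_e^{n_e}\prod_vw(v)^{-n_v}$. Here $w(v)$ is the total conductance at $v$, the exponents are nonnegative, and $n_{ab}=n_{ac}=n_c=0$. Exchanging the values of $w_{ab}$ and $w_{ac}$ changes only the factor $w(b)^{-n_b}$, which decreases in $w_{ab}$. Hence $\E[(w_{ab}-w_{ac})\Psi]\le0$. There are at least $|U|/2$ choices of $c$. So for every set $A$, a step into $A$ along an uncrossed closed edge is at most $2|A|/|U|$ times as likely as a step into $U$.

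A walk enters a new cluster only along an uncrossed closed edge, so (a) follows from Wilson's algorithm.

For (b), start both walks at independent uniform vertices. A walk steps into $U$ at most once, so the first walk visits a cluster $B$ with probability at most $|B|/n+2|B|/|U|$. Let $A$ consist of the clusters $B\not\subset U$ that it visits, together with the set $Q$ in which it ends. Then $\E|A|\le s+3\sum_{B\not\subset U}|B|^2/|U|$. All edges from $V\setminus(A\cup U)$ to $A$ are closed, so the second walk meets $A$ with conditional probability at most $3|A|/|U|$. If it does not, the two roots lie in different sets of the partition.
\end{proof}

\subsection{Building up to the giant}

\begin{lemma}\label{L:multi}
Let $\eta\to0$, $\eta^3n\to\infty$ and $\eta\ge\eps\log^{3/2}(\eta^3n)$. W.h.p.\ every vertex is within $\cT$-distance $C\eta^{-1}\log(\eta^3n)+C\log^2n$ of $\cC((1+\eta)/n)$.
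\end{lemma}

\begin{proof}
Let $\eta_i=1.1^i\eta$, $p_i=(1+\eta_i)/n$ and $\cC^i=\cC(p_i)$. Let $I$ be the last index with $\eta_I\le\eta_*$. By (R3), w.h.p.\ $|\cC^i|\ge\frac32\eta_in$ for all $i\le I$. When this bound holds for $i$, Lemma \ref{L:complement} dominates $G_{p_{i+2}}\setminus\cC^i$ by a random graph of mean degree $1-\eta_i/4$. By (R2) and Lemma \ref{L:paths}, outside an event of probability $C/(\eta_i^3n)$ this graph has no component of size $\eta_in$ and no path of length $C\eta_i^{-1}\log(\eta_i^3n)$. In particular $\cC^i\subset\cC^{i+1}$.

By Lemma \ref{L:gap}, outside an event of probability $C(\eta_i^3n)^2e^{-\eta_i/(10\eps)}$ the paths of $\cT$ between vertices of $\cC^{i+1}$ lie in $G_{p_{i+2}}$. Every vertex of $\cC^{i+1}$ is then within distance $C\eta_i^{-1}\log(\eta_i^3n)$ of $\cC^i$. The probabilities sum to $o(1)$ and the distances to $O(\eta^{-1}\log(\eta^3n))$.

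Finally, apply Lemma \ref{L:explore}(a) with $p=p_I$, $U=\cC^I$ and $Y=V$. W.h.p.\ every path of $\cF_U$ meets $O(\log n)$ clusters, and those outside $U$ have size $O(\log n)$ by (R4). Now use (U2).
\end{proof}

\section{The critical window and high disorder}\label{S:window}

In this section $\beta n^{-4/3}\to\lambda\in(0,\infty]$. Let $p(t)=(1+tn^{-1/3})/n$ and $\cC_t=\cC(p(t))$. Let $\cT^t$ be the weighted UST of $\cC_t$.

\subsection{Breaking cycles at positive temperature}

We recall from \cite{ABG12} and \cite[Section 4]{ABGM17} that $n^{-1/3}\cC_t\Rightarrow\mathscr G_t$ for fixed $t$. More precisely, $\cC_t$ is a tree with a tight number of extra edges. This tree, marked by the endpoints of the extra edges, converges in the pointed GHP topology to a compact real tree with a non-atomic measure and finitely many marked pairs. Identifying each pair gives $\mathscr G_t$. The $2$-core is a union of paths between its branch points, called \emph{kernel edges}; a core that is a cycle counts as one loop. The kernel and its rescaled edge lengths converge jointly with the rest.

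Give each kernel edge $k$ of $\mathscr G_t$ an independent Poisson process $\xi_{k,1}<\xi_{k,2}<\cdots$ on $(0,\infty)$, whose rate is the length of $k$. Among the sets $A$ of kernel edges whose complement is a spanning tree of the kernel, choose one with probability proportional to
\[
\prod_{k\in A}\ \sum_{j\ge1}e^{-\lambda\xi_{k,j}} .
\]
For $\lambda=\infty$, choose the one that minimizes $\sum_{k\in A}\xi_{k,1}$. Cut each edge of $A$ at an independent uniform point. We denote the resulting real tree, with its length metric, by $\sM_{\lambda,t}$.

\begin{lemma}\label{L:fixedt}
For fixed $t$, we have $n^{-1/3}\cT^t\Rightarrow\sM_{\lambda,t}$.
\end{lemma}

\begin{proof}
A spanning tree of $\cC_t$ omits one edge from each kernel edge in a set $A$ as above. Its weight is proportional to the product of the resistances of the omitted edges. So $A$ has probability proportional to $\prod_{k\in A}\sum_{e\in k}e^{-\beta(p(t)-\omega_e)}$. Given the graph $\cC_t$, the $\omega_e$ are i.i.d.\ uniform on $[0,p(t)]$. Thus the points $n^{4/3}(p(t)-\omega_e)$, $e\in k$, converge to $(\xi_{k,j})_j$. Their intensity is bounded, so the law of $A$ converges. By exchangeability along each kernel edge, the omitted edges have independent uniform positions given $A$.

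We may add the cut points to the marks in the pointed convergence. In the limit they are almost surely not branch points, as there are only countably many of these. The finitely many pieces between the cuts therefore converge as marked spaces, and so does the tree obtained by gluing them along the extra edges.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}(i)}

\begin{proposition}\label{P:window}
Let $t=t(n)\to\infty$ with $t\le\log n$. W.h.p.
\begin{equation}\label{eq:cover}
\cN\big(n^{-1/3}\cT,c/t\big)\ge ct^3,\qquad\cN\big(n^{-1/3}\cT,Ct^{-1}\log t\big)\le Ct^3 .
\end{equation}
Moreover, there is a coupling under which $d_{\rm GHP}(n^{-1/3}\cT,n^{-1/3}\cT^t)\to0$ in probability.
\end{proposition}

\begin{proof}
Let $s=t-\sqrt t$ and $L=n^{1/3}t^{-1}\log t$. As in the proof of Lemma \ref{L:multi}, w.h.p.\ $\cC_s\subset\cC_t$ and $\ell(G_{p(t)}\setminus\cC_s)\le CL$. By (R3), $|\cC_s|/|\cC_t|\to1$ in probability.

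Let $\tau$ and $\tau'$ be the subtrees of $\cT$ and $\cT^t$ spanned by the vertices of $\cC_s$. For any possible value $\mathsf t\subset\cC_t$ of $\tau$, we have $\{\tau=\mathsf t\}=\{\mathsf t\subset\cT\}$. By (U1), we can therefore couple $\tau$ and $\tau'$ given $\omega$ so that they agree whenever $\tau\subset\cC_t$. By Lemma \ref{L:gap} this happens w.h.p., since $t^6e^{-c\sqrt t}\to0$. Using also Lemma \ref{L:multi}, w.h.p.\ both $\cT$ and $\cT^t$ lie within distance $CL$ of $\tau=\tau'$.

\emph{Covering numbers.} The graph $\cC_t$ has diameter at most $CL$, and $\cT^t$ omits $O(t^3)$ of its edges. The balls of radius $CL$ around one fixed vertex and around the endpoints of the omitted edges therefore cover $\cT^t$. This gives the upper bound in \eqref{eq:cover}.

The edges of the $2$-core of $\cC_s$ that are not omitted belong to $\tau'$. By (R3), they form $O(t^3)$ edge-disjoint paths of total length at least $t^2n^{1/3}$. Root $\tau'$ anywhere. Splitting these paths gives $ct^3$ edge-disjoint paths directed towards the root, each of length $cn^{1/3}/t$. Their lower endpoints are at mutual distance at least $cn^{1/3}/t$. This gives the lower bound.

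\emph{Measures.} Let $U$ be the vertex set of $\cC_t$. Given $\omega$, sample $\cF_U$ independently of $(\tau,\tau')$. If $\tau\subset\cC_t$, the spatial Markov property and (U2) let us complete $\tau$ to $\cT$ so that $\cF_U\subset\cT$. Each vertex then has the same nearest point in $\tau$ as its root in $\cF_U$.

Let $\mu_u$ be the fraction of vertices with root $u\in U$. Given $\cG_{p(t)}$, the vector $(\mu_u)$ is exchangeable. It is also independent of $\tau'$, because the law of $\tau'$ given $\omega$ is $\cG_{p(t)}$-measurable. For any set $E\subset U$ determined by $\cG_{p(t)}$ and $\tau'$, it follows that
\[
\E\big[(\mu(E)-|E|/|U|)^2\bigm|\cG_{p(t)},\tau'\big]\le\E\Big[\sum_u\mu_u^2\Bigm|\cG_{p(t)}\Big]=\OP(t^{-3}),
\]
by Lemma \ref{L:explore}(b), Lemma \ref{L:complement} and (R2). Since \eqref{eq:cover} holds however slowly $t$ diverges, $\cN(n^{-1/3}\tau',\delta)$ is tight for each $\delta>0$. Apply the last display to $U\setminus\cC_s$, and to a partition of $\cC_s$ into a tight number of sets of $\tau'$-diameter at most $2\delta n^{1/3}$. We find that the projections onto $\tau$ of the uniform measures of $\cT$ and $\cT^t$ have Prokhorov distance $\oP(1)$ after rescaling.
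\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(i)]
Let $d$ be the Prokhorov distance between laws on the GHP space, which is complete and separable. By Proposition \ref{P:window} and Lemma \ref{L:fixedt},
\[
\lim_{t\to\infty}\limsup_{n\to\infty}d\big(n^{-1/3}\cT,\sM_{\lambda,t}\big)=0 .
\]
So the laws of $\sM_{\lambda,t}$ are Cauchy as $t\to\infty$. We define $\sM_\lambda$ as their limit, and $n^{-1/3}\cT\Rightarrow\sM_\lambda$ follows. If $\beta$ grows fast enough, then $\cT$ is w.h.p.\ the MST. This identifies $\sM_\infty$.
\end{proof}

\section{Intermediate disorder and the Gaussian free field}\label{S:field}

From now on $n\ll\beta\ll n^{4/3}$, that is, $\eps\to0$ and
\[
N:=\eps^3n\to\infty .
\]
No lower bound on the growth of $N$ is assumed. Let $p_-=(1-\eps)/n$ and $\cG=\cG_{p_-}$. Edges of $G_{p_-}$ are \emph{open}, the others are \emph{closed}, and a \emph{cluster} is a $p_-$-cluster. We normalize $w_e=e^{-\beta(\omega_e-p_-)}$ and call this network $G$. The resistance of an edge has density $1/(\beta r)$ on $[r_0,r_0e^\beta]$, where $r_0=e^{-(1-\eps)/\eps}$. It is at most $1$ exactly when the edge is open.

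For $0<\delta\le1$, let $\cL_\delta$ be the union of the clusters with at least $\delta\eps^{-2}$ vertices. By (R2), w.h.p.\ $|\cL_\delta|\asymp\eps n/\sqrt\delta$.

\subsection{Averaging out the closed edges}

Let $o$ be a uniform vertex of $\cL_1$. Given $w$ and $o$, let $x:V\to\mathbb C$ be the Gaussian free field with $x_o=0$, independent of $\cT$. By the matrix-tree theorem its density is
\[
\pi^{-(n-1)}Z(w)\exp\Big(-\sum_{uv}w_{uv}|x_u-x_v|^2\Big),\qquad Z(w)=\sum_T\prod_{e\in T}w_e .
\]
We have $\E[|x_u-x_v|^2\mid w]=R(u,v)$. Define
\[
J(s)=\frac{\E[w_ee^{-sw_e}\mid e\text{ closed}]}{\E[e^{-sw_e}\mid e\text{ closed}]},\qquad J_{uv}=J(|x_u-x_v|^2).
\]

\begin{lemma}\label{L:smooth}
Given $(\cG,o,x)$, the tree $\cT$ is the weighted UST with conductance $w_e$ on open edges and $J_e$ on closed edges.
\end{lemma}

\begin{proof}
In the joint density of $(w,x,\cT)$, the factor $Z(w)$ of the field cancels the factor $1/Z(w)$ of the tree. What remains is a product over edges. Integrating out a closed edge $e=uv$ gives $\E[w_ee^{-w_e|x_u-x_v|^2}\mid e\text{ closed}]$ if $e\in\cT$, and $\E[e^{-w_e|x_u-x_v|^2}\mid e\text{ closed}]$ otherwise. The ratio of the two is $J_e$.
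\end{proof}

With $w_0=e^{-\beta(1-p_-)}$, we have $J(s)=\int_{w_0}^1e^{-sw}dw\big/\int_{w_0}^1e^{-sw}w^{-1}dw$. This function is decreasing and at least $w_0$. Its denominator is at most $\beta$, and is at least $c\beta$ for $s\le e^{\beta/2}$. Hence, uniformly in $s\ge0$,
\begin{equation}\label{eq:J}
\frac c{\beta(1+s)}\le J(s)\le\frac C{\beta(1+s)}+Ce^{-\beta/2},\qquad\beta J(s)\to\int_0^1e^{-sw}dw .
\end{equation}

Let $\widehat G$ be the network consisting of the open edges together with an edge of conductance $J_{uv}$ for \emph{every} pair $u,v$, loops included. This multiplies the conductance of an open edge by at most $1+C/\beta$. Since $n/\beta\to0$, we may and do couple $\cT$ with the weighted UST of $\widehat G$ so that w.h.p.\ they coincide and no $J$-edge parallel to an open edge is used.

\subsection{Properties of the field}

Let $D_v=\sum_uJ_{uv}$ and $D(X)=\sum_{v\in X}D_v$. A step of the random walk on $\widehat G$ along a $J$-edge is a \emph{jump}. The piece of the walk between two consecutive jumps is a \emph{sojourn}, and it stays in one cluster. For a cluster $B$, let $w_B(v)$ be the total open conductance at $v$, and let $L_B$ be the Laplacian. A sojourn in $B$ started from the measure $D$ has distribution
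\begin{equation}\label{eq:Q}
\Q_{B,D}(v_0,\dots,v_k)=D_{v_0}D_{v_k}\frac{\prod_{i=1}^kw_{v_{i-1}v_i}}{\prod_{i=0}^k(w_B(v_i)+D_{v_i})} .
\end{equation}
Its endpoints have joint distribution $D_u(L_B+D)^{-1}(u,v)D_v$, and both marginals equal $D$. Set
\[
\Psi_1(B,D)=\int|\LE(\zeta)|\,\Q_{B,D}(d\zeta),\qquad
\Psi_2(B,D)=\Q_{B,D}^{\otimes2}\big(\zeta'\cap\LE(\zeta)\ne\emptyset\big),
\]
and $S_j=\sum_B\Psi_j(B,D)$. The next proposition contains all we need to know about $x$. It is proved in Sections \ref{S:resistance} and \ref{S:constant}.

\begin{proposition}\label{P:field}
\begin{enumerate}[\rm(a)]
\item $D(V)=\OP(N)$ and $\max_vD_v=\OP(\eps^2)$.
\item If $t_n\to\infty$ and $X=\{v:|x_v|>t_n\}$, then $D(X)=\oP(N)$ and $|X\cap\cL_1|=\oP(\eps n)$.
\item If $0<\gamma<1/2$ is fixed and $X=\{v:|x_v|>N^\gamma\}$, then w.h.p.\ $D(X)\le N^{1-\gamma/9}$ and $|X\cap\cL_1|\le N^{-4}\eps n$.
\item $S_1=(4\theta+\oP(1))\eps^2n$ and $S_2=(4\theta^2+\oP(1))\eps^3n$, where $\theta=e^{\gamma_E-1}$ and $\gamma_E$ is Euler's constant.
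\end{enumerate}
\end{proposition}

\section{Convergence to the Brownian CRT}\label{S:CRT}

\subsection{Gluing a forest}

For each $n$, let $F$ be a forest on $V$ with components $F_i$. Let $\nu$ be a probability measure on $V$ with $p_i:=\nu(F_i)>0$. Complete $F$ to a tree $T$ with probability proportional to the product of $\nu_u\nu_v$ over the added edges $uv$. Let $y$ have law $\nu$, and let $y'$ have law $\nu$ conditioned on the component of $y$. Put
\[
\sigma^2=\sum_ip_i^2,\qquad\bar d=1+\E\,d_F(y,y'),\qquad\Delta=1+\max_i\diam F_i .
\]

\begin{lemma}\label{L:glue}
Suppose that $\sigma\to0$ and that there are at most $\sigma^{-3}$ components. Suppose also that $\max_i|F_i|=o(n)$, and that $\max_ip_i\le\sigma^{1+a}$ and $\Delta\le\sigma^{a-1}\bar d$ for a fixed $a>0$. Then $(\sigma/\bar d)\,T\Rightarrow\sT$.
\end{lemma}

\begin{proof}
Let $(y_j,y_j')_{j\ge0}$ be i.i.d.\ copies of $(y,y')$. Whenever $j\ge1$ and $y_j$ is the first term in its component, add the edge $y_{j-1}y_j'$. By the Aldous--Broder algorithm on the components, this produces $T$. Let $j_1<j_2<\cdots$ be the remaining positive times, and set $z_0=y_0'$ and $z_k=y_{j_k-1}$.

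We use two results of \cite{CP00}. First, the components of $z_0,z_1,\dots$ are i.i.d.\ with law $(p_i)$ and independent of the unrooted tree on the components. The variables $z_k$ are not used as endpoints of added edges, so they are i.i.d.\ with law $\nu$ and independent of $T$. Second, since $\max p_i=o(\sigma)$, the points $(\sigma j,\sigma j')$ with $j<j'$ and $y_j,y_{j'}$ in one component converge to a Poisson process of unit rate. The lengths $1+d_F(y_j,y_j')$ are i.i.d.\ with mean $\bar d$, and are bounded by $\Delta=o(\bar d/\sigma)$. They therefore satisfy the law of large numbers on the time scale $1/\sigma$. Hence the rescaled subtree spanned by $z_0,\dots,z_k$ converges to the $k$-th tree in the line-breaking construction of $\sT$ \cite{Ald91,Ald93}.

\emph{Tightness.} Let $A_k$ be the union of the components met by this subtree, which are those seen before time $j_k$. Take $k=4^i\le\sigma^{-a}$ and $m=\lfloor2^i/\sigma\rfloor$, so that $m\max p_j\le1$. The number of coincident pairs among the first $m$ components has mean at most $k/2$ and variance $O(k)$. The total mass of these components has mean at least $m\sigma^2/2$ and variance at most $m\sigma^2\max p_j$. Thus
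\begin{equation}\label{eq:Ak}
\P\big(\nu(A_{4^i})<2^i\sigma/4\big)\le C2^{-i}.
\end{equation}
Given the tree on $A_k$, Wilson's algorithm produces the path from any other component to $A_k$ by loop-erasing an i.i.d.\ sequence of components. The endpoints of the edges are again independent. If $\nu(A_k)\ge2^i\sigma/4$, the sequence has more than $g=\lceil2^{-i/2}/\sigma\rceil$ terms with probability at most $\exp(-2^{i/2}/4)$. The first $g$ lengths sum to more than $2g\bar d$ with probability at most $\exp(-cg\bar d/\Delta)\le\exp(-c2^{i/2})$. Take a union bound over $z_0,\dots,z_{4k}$ for each $i$, and over all components for the last $i$. Summing over $i$ gives
\[
\lim_{k\to\infty}\limsup_{n\to\infty}\P\big(\max_vd_T(v,A_k)>\delta\bar d/\sigma\big)=0\qquad\text{for every }\delta>0.
\]
Together with the convergence of the sampled subtrees, this proves GHP convergence when $T$ carries the measure $\nu$; see \cite{Ald93,ALW16}.

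\emph{The uniform measure.} Fix $k_0<k=4^i$. Partition $A_{k_0}$ into a tight number of sets of small rescaled diameter, and extend the partition to $V$ by nearest-point projection. Both $\nu$ and the uniform measure give mass $o(1)$ to each component. They give mass $\oP(1)$ to $A_k$, because a given component appears among the first $O(1/\sigma)$ terms with probability $o(1)$.

Condition on the tree on $A_k$. The path from any $v\notin A_k$ enters $A_k$ at a point with law $\nu(\cdot\mid A_k)$. By Wilson's algorithm, the paths from two distinct components merge before $A_k$ with probability at most $2\max p_j/\nu(A_k)+\sigma^2/\nu(A_k)^2$. Otherwise their entrance points are independent. Outside the event in \eqref{eq:Ak}, this bound is at most $16/k+o(1)$. So under either measure, the mass of each part $E$ is within $O(k^{-1/2})+\oP(1)$ of $\nu(E\mid A_k)$ in conditional $L^2$. Letting $k\to\infty$ and then $k_0\to\infty$ shows that the two measures have Prokhorov distance $\oP(1)$.
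\end{proof}

\subsection{Cells}

The tree $\cT$ may split a cluster, so we also need slightly smaller sets that it does not split.

\begin{lemma}\label{L:cells}
There is a $\cG$-measurable family of disjoint sets, called cells, each contained in a cluster, with the following property. If $U$ is the union of the cells in $\cL_1$, then w.h.p.:
\begin{enumerate}[\rm(i)]
\item each cell has $N^{o(1)}\eps^{-2}$ vertices, and $|U|\asymp\eps n$;
\item any two vertices of a cell are joined in $\cT$ by an open path, of length at most $N^{o(1)}/\eps$;
\item every vertex is within $\cT$-distance $N^{o(1)}/\eps$ of $U$;
\item $\sum_Q\mu_Q^2\le N^{-1+o(1)}$, where $\mu_Q$ is the fraction of vertices whose root in $\cF_U$ lies in the cell $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first obtain (i), (ii) and the following statement:
\begin{equation}\label{eq:net}
\text{w.h.p.\ every path of $\cT$ that avoids all cells has length at most $N^{o(1)}/\eps$.}
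\end{equation}
If $\eps\ge(\log n)^{-3}$, then $\eps=N^{o(1)}$, and we let every vertex be a cell.

Otherwise let $\eta=\eps\log^2N$ and $k=\eta^{-2}/\log N$. The cells are the $(1-\eta)/n$-clusters with at least $k$ vertices. Their sizes are as claimed by (R2). Let $B'$ be the $(1-\eta)/n$-cluster of a vertex, and let $B$ be its cluster. Exploring the open edges that leave $B'$ gives $\E[|B\setminus B'|;|B'|<k]\le C\sqrt k\,\eta/\eps$. Hence $\P(|B'|<k,|B|\ge\eps^{-2})=o(\eps)$, which proves (i). Part (ii) follows from Lemma \ref{L:gap} with $q=p_-$, and from Lemma \ref{L:paths}.

By Lemmas \ref{L:multi} and \ref{L:gap}, w.h.p.\ every path of $\cT$ lies in $G_{(1+2\eta)/n}$, apart from two end segments of length $N^{o(1)}/\eps$. The cells cover at least $c\eta n\sqrt{\log N}$ vertices. By Lemma \ref{L:complement}, the rest of $G_{(1+2\eta)/n}$ is dominated by a random graph of mean degree $1-\eta$. So Lemma \ref{L:paths} gives \eqref{eq:net}.

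In both cases there are at most $N^{1+o(1)}$ cells, and at most $N^{o(1)}$ in each cluster. The clusters that contain a cell have total size at most $N^{o(1)}\eps n$. Choose one vertex in each cell. By Lemma \ref{L:explore}(a) and a union bound, w.h.p.\ the path of $\cF_U$ from each chosen vertex meets at most $N^{o(1)}$ cells. With (U2), (ii) and \eqref{eq:net}, this proves (iii). Part (iv) follows from Lemma \ref{L:explore}(b), since $\sum_B|B|^2=\OP(n/\eps)$.
\end{proof}

\subsection{Red edges}

Let $h_v=\mathbf 1_{v\in U}/(1+|x_v|^2)$ and $\nu=h/h(V)$. By \eqref{eq:J}, there is a constant $c_0>0$ with $c_0h_uh_v/\beta\le J_{uv}/2$. Split each $J$-edge into two parallel edges, a \emph{red} one of conductance $c_0h_uh_v/\beta$ and the remainder. Put $H=c_0h(V)^2/\beta$. By Proposition \ref{P:field}(b), both $H/N$ and $N/H$ are tight.

Let $F$ be the forest of non-red edges in the weighted UST of $\widehat G$. Given $F$, the tree is exactly as in Lemma \ref{L:glue}. By the weighted Cayley formula, the red completions of $F$ have total weight proportional to $\prod_iH\nu(F_i)$. So $F$ has the law of the forest produced by Wilson's algorithm when the walk on $\widehat G$ is killed at its first red jump. In that construction, given $F$, the roots are independent with laws $\nu(\cdot\mid F_i)$.

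\begin{lemma}\label{L:blue}
Let $\kappa=10^{-3}$. W.h.p.\ $\max_ip_i\le N^{-1/2-\kappa}$. Moreover,
\[
\sigma^2=(1+\oP(1))\,S_2/H^2,\qquad\bar d=(1+\oP(1))\,S_1/H .
\]
\end{lemma}

\begin{proof}
Write $\bP$ for the law given $(\cG,o,x)$. After discarding an event of arbitrarily small probability, we may assume that Proposition \ref{P:field} and the cluster estimates hold with deterministic constants and rates. In particular $H\asymp D(V)\asymp N$.

\emph{Step 1: regeneration.} After a red jump the walk has law $\nu$, whatever its past. The red jumps thus cut the walk into i.i.d.\ \emph{excursions} $\xi$, each of them a killed walk started from $\nu$. The sojourns form a Markov chain with stationary law $\Q/D(V)$, where $\Q=\sum_B\Q_{B,D}$. Let $\bP_\st$ be the law of the two-sided stationary chain $(\zeta_j)$, which is invariant under time reversal. Let $B_j$ be the cluster of $\zeta_j$, and let $\xi_0$ be the excursion that contains $\zeta_0$. The cycle formula for regenerative processes reads
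\begin{equation}\label{eq:cycle}
\bE\sum_{\zeta\in\xi}\Phi(\zeta,\xi)=\frac{D(V)}H\,\bE_\st\Phi(\zeta_0,\xi_0).
\end{equation}
By Proposition \ref{P:field}(a), (R2) and Lemma \ref{L:paths},
\begin{equation}\label{eq:moments}
\bE_\st\big[D(B_0)^2+\eps^2\ell(B_0)^2\big]\le C,\qquad\max_BD(B)\le C\log N .
\end{equation}

Choose a constant $K$ such that $X=\{u\in U:|x_u|\le K\}$ has size $\asymp\eps n$. Then $D_v\ge c\eps^2/(1+|x_v|^2)$ for all $v$, so
\begin{equation}\label{eq:spread}
\bP(\text{a jump from $v$ lands in a given cluster})\le C(1+|x_v|^2)N^{-1}\log N .
\end{equation}
Let $s\ge1$. A jump from a vertex with $|x_v|^2\le s$ lands at $u\in X$ with probability at least $cD_u/(sN)$. The endpoint kernel of $\Q$ is positive semidefinite. By Cauchy--Schwarz, the sojourns from $X$ to $X$ therefore have mass at least $D(X)^2/D(V)\ge cN$. A jump from $X$ is red with probability at least $c$. So the jump that follows the one from $v$ is red with probability at least $c/s$. By Markov's inequality applied to the fraction of jumps made from $\{|x_v|^2>s\}$, the number $|\xi_0|$ of sojourns in $\xi_0$ satisfies
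\[
\bP_\st(|\xi_0|>k)\le CN^{-1}D(\{v:|x_v|^2>s\})+Ce^{-ck/s}.
\]
Thus $|\xi_0|$ is tight by Proposition \ref{P:field}(b). Part (c) with $\gamma=1/20$ gives
\begin{equation}\label{eq:long}
\bP_\st(|\xi_0|>N^{1/5})\le CN^{-1/180}.
\end{equation}
By tightness and \eqref{eq:spread}, w.h.p.\ the sojourns of $\xi_0$ lie in distinct clusters.

\emph{Step 2: one and two excursions.} If the sojourns of $\xi$ lie in distinct clusters, then $|\LE(\xi)|=\sum_{\zeta\in\xi}|\LE(\zeta)|$. In any case, both sides are at most the sum of $\ell(B)$ over the clusters of its sojourns. By \eqref{eq:cycle}, \eqref{eq:moments} and Cauchy--Schwarz, $\eps|\LE(\xi)|$ is uniformly integrable and
\begin{equation}\label{eq:length}
\bE|\LE(\xi)|=S_1/H+o(1/\eps).
\end{equation}

For independent excursions $\xi,\xi'$, let $Z$ count the pairs of sojourns, one from each, that lie in a common cluster. For any event $E$ that depends on only one excursion,
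\begin{equation}\label{eq:Z}
\bE[Z;E]\le CN^{-1}\bE_\st[D(B_0);E]\le CN^{-1}\bP_\st(E)^{1/2}.
\end{equation}
We claim that $\bE[Z;Z\ge2]=o(1/N)$. By \eqref{eq:Z}, we may restrict to excursions with at most $k$ sojourns, in distinct clusters and with all endpoints in $\{|x_v|\le k\}$, where $k$ is a large constant. Apply \eqref{eq:cycle} to both excursions. The event $B_0=B_0'$ has probability $O(1/N)$. For $Z\ge2$, some $\zeta_j'$ with $0<|j|\le k$ must also fall in a cluster of $\xi_0$. Given $\xi_0$ and $\zeta_0'$, this has probability $o(1)$ by \eqref{eq:spread} and time reversal. The claim follows.

If $Z=1$ and the sojourns of $\xi$ lie in distinct clusters, then $\xi'$ meets $\LE(\xi)$ exactly when the corresponding event holds for the two sojourns. Therefore
\begin{equation}\label{eq:alpha}
\alpha:=\bP(\xi'\cap\LE(\xi)\ne\emptyset)=S_2/H^2+o(1/N).
\end{equation}

\emph{Step 3: the forest.} Begin Wilson's algorithm with $m=\lceil N^{1/2+\kappa}\rceil$ independent excursions $\xi_j$. Their starting points $y_j$ are i.i.d.\ with law $\nu$ and independent of $F$. Say that two excursions \emph{touch} if they share a cluster, and call $\xi$ \emph{long} if $|\xi|>N^{1/5}$. By \eqref{eq:long} and \eqref{eq:Z}, the probability that a long excursion touches another one is $O(m^2N^{-1-1/360})=o(1)$. A given excursion that is not long is touched by a new one with probability $O(N^{-4/5}\log N)$. So the expected number of triples in which such an excursion touches two others is $O(m^3N^{-9/5}\log N)=o(1)$.

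Hence w.h.p.\ each excursion touches at most one other. Then no three of the $y_j$ share a component of $F$. Also, for $i<j$, the points $y_i$ and $y_j$ share a component exactly when $\xi_j$ meets $\LE(\xi_i)$. The first fact implies that w.h.p.\ $\max p_i\le1/m$, since a heavier component receives three points with probability bounded away from zero.

Let $A$ be the number of pairs that share a component. After discarding long excursions, the bound on triples and Chebyshev's inequality give $A=(1+\oP(1))\binom m2\alpha$, which tends to infinity. Given $F$ with $\max p_i\le1/m$, the variable $A$ has mean $\binom m2\sigma^2$ and variance $O(m^2\sigma^2)$. So $\sigma^2=(1+\oP(1))\alpha$.

Finally, let $L_j$ be the number of vertices on the path from $y_j$ to its root. Then $\bar d=\bE[L_1\mid F]$. Put $L_j^K=(\eps L_j)\wedge K$. Since $\xi_1$ and $\xi_2$ touch with probability $o(1)$,
\[
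\bE\big[\bE[L_1^K\mid F]^2\big]=\bE[L_1^KL_2^K]+o(1)=\bE[L_1^K]^2+o(1).
\]
Uniform integrability and \eqref{eq:length} now give the claim for $\bar d$.
\end{proof}

\subsection{Proofs of Theorem \ref{T:main}(ii) and Theorem \ref{T:family}}

\begin{proof}[Proof of Theorem \ref{T:main}(ii)]
We check that w.h.p.\ $F$ satisfies the assumptions of Lemma \ref{L:glue}. By Lemma \ref{L:blue}, $\sigma$ is of order $N^{-1/2}$, $\bar d$ is of order $1/\eps$, and $\max p_i\le N^{-1/2-\kappa}$.

By Lemma \ref{L:cells}(ii), each cell lies in one component of $F$. Each component meets $U$, so there are at most $N^{1+o(1)}$ components. By Proposition \ref{P:field}(c) with $\gamma=\kappa/10$, at least half of the vertices of each cell in $U$ have $|x_v|\le N^{\kappa/10}$. Such a cell therefore has $\nu$-mass at least $N^{-1-\kappa/4}$. Hence a component contains at most $N^{1/2-3\kappa/4}$ of them.

Red edges have both endpoints in $U$. So the shortest path in $\cT$ from a vertex to $U$ lies in $F$, and Lemma \ref{L:cells}(ii) and (iii) give $\Delta\le N^{1/2-\kappa/2}/\eps$. For the same reason $\cF_U\subset F$ in the coupling (U2). Cauchy--Schwarz and Lemma \ref{L:cells}(iv) then give $|F_i|/n=\sum_{Q\subset F_i}\mu_Q\le N^{-1/4}$.

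Thus Lemma \ref{L:glue} applies with $a=\kappa/2$. By Lemma \ref{L:blue} and Proposition \ref{P:field}(d),
\[
\bar d/\sigma=(1+\oP(1))\frac{S_1}{\sqrt{S_2}}=(1+\oP(1))\,2\sqrt{\eps n}=(1+\oP(1))\frac{2n}{\sqrt\beta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:family}]
Let $\lambda_k\in(0,\infty)$ converge to $\lambda\in[0,\infty]$. Choose an increasing sequence $n_k$ with $\lambda_kn_k^{1/3}\to\infty$ such that, for $\beta_k=\lambda_kn_k^{4/3}$, the law of $n_k^{-1/3}\cT_{n_k,\beta_k}$ is within $1/k$ of that of $\sM_{\lambda_k}$. Apply Theorem \ref{T:main} along this sequence. Part (i) gives continuity when $\lambda>0$. Part (ii) gives the limit at $\lambda=0$, since $\sqrt{\beta_k}/(2n_k)=\frac12\sqrt{\lambda_k}\,n_k^{-1/3}$.

The bounds \eqref{eq:cover} hold however slowly $t$ diverges. After changing the constants, they therefore hold for $\sM_\lambda$ with probability tending to one as $t\to\infty$. This gives the covering exponent.
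\end{proof}

\section{Effective resistances}\label{S:resistance}

In this section we prove parts (a)--(c) of Proposition \ref{P:field}. All resistances refer to $G$.

\subsection{Upper bounds on conductances}

Let $P_rf(s)$ be the expectation of $f$ at a sum of $\mathrm{Poisson}(s/r)$ independent exponential variables of mean $r$. The operator $P_r$ maps $1-e^{-cs}$ to $1-e^{-s/(r+1/c)}$, so it adds a resistance $r$ in series. The random sum has mean $s$ and variance $2rs$. If $f$ is concave and increasing with $f(0)=0$, then Jensen's inequality gives
\begin{equation}\label{eq:Pr}
P_rf\le f,\qquad P_rf(s)\le\min\{1,s/r\}\,f(s+r).
\end{equation}
For the second bound we first condition on the sum being nonzero.

\begin{lemma}\label{L:apriori}
Let $S\subset V$ with $|S|\le\eps n$, and condition on all edges between $S$ and $V\setminus S$ being closed. Let $u\notin S$, and let $W$ be a uniform subset of $V\setminus(S\cup\{u\})$ of a given size at most $\eps^2n$. Then $Y=\mathsf C(u,S\cup W)$ satisfies
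\begin{equation}\label{eq:AP1}
\P(Y\ge1/r)\le C\eps\log(2r),\qquad r\ge1 .
\end{equation}
Suppose that $p=p_-$, or that $S=\emptyset$ and $p_-\le p\le1/2$. With $a=e^{-\beta(p-p_-)}$,
\begin{equation}\label{eq:AP2}
\E\big[Y\wedge1;\,|B_p(u)|\le k\big]\le C\big(\sqrt k+k(np-1)_+\big)\big(|W|/n+\eps^2a\log(2/a)\big).
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:AP1} we may fix $W$, by symmetry. Let $Y_v$ be the conductance from $v$ to $S\cup W$ when $u$ is deleted, with $Y_v=\infty$ on $S\cup W$. Then
\begin{equation}\label{eq:subadd}
Y\le\sum_{v\ne u}\big(1/w_{uv}+1/Y_v\big)^{-1}.
\end{equation}
To see this, let $\varphi_v$ be the potential that is $1$ at $v$ and $0$ on $S\cup W$. The energy of $\max_vt_v\varphi_v$ is at most $\sum_vt_v^2Y_v$. Use this test function off $u$, and optimize over $t_v\in[0,1]$.

Let $f(s)=1-\E e^{-sY}$ and $\Lambda(s)=\log(e+s)$, and let $s$ maximize $f/\Lambda$. It suffices to show that $f\le C\eps\Lambda$ at this point, so we may assume $\eps\Lambda(s)\le1$. Use the first bound in \eqref{eq:Pr} for $r\le1+s$, and the second bound and maximality for $r>1+s$. This gives
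\[
K:=\eps\int_{r_0}^\infty P_rf(s)\frac{dr}r\le\big(1+C\eps\Lambda(s)\big)f(s).
\]
For $v\notin S\cup W$, the $Y_v$ are increasing functions of the conductances, and each is stochastically smaller than $Y$. So \eqref{eq:subadd} and Harris' inequality give
\[
-\log(1-f(s))\le-n\log(1-K/n)+C\eps^2\Lambda(s),
\]
where the last term accounts for the edges from $u$ to $S\cup W$. The left side is at least $f+f^2/2$. Hence $f^2/2\le C\eps\Lambda f+Cf^2/n+C\eps^2\Lambda$ at $s$, which proves \eqref{eq:AP1}.

For \eqref{eq:AP2}, condition on $B=B_p(u)$. It meets $W$ with probability at most $C|B||W|/n$. If it does not, contract $B$ and apply \eqref{eq:subadd}. The edges leaving $B$ have conductance below $a$, and \eqref{eq:AP1} gives $\E[w\wedge Y]\le C\eps w\log(2/w)$ for $w\le1$. So the conditional mean of $Y$ is at most $C|B|\eps^2a\log(2/a)$. Finally, bound $\E[|B|;|B|\le k]$ by (R1).
\end{proof}

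Let $\rho_u$ be the least $r\ge1$ such that at least $\eps n/\sqrt N$ vertices $v\ne u$ have $R(u,v)\le r$.

\begin{lemma}\label{L:rho}
Simultaneously for all $r\ge1$,
\begin{equation}\label{eq:rho1}
\#\{u:\rho_u\le r\}\le\OP(\eps n)\log^{3/2}(2r).
\end{equation}
For $p_-\le p\le1/2$ and $a=e^{-\beta(p-p_-)}$,
\begin{equation}\label{eq:rho2}
\E\big[\rho_u^{-1};|B_p(u)|\le k\big]\le C\eps^2\big(\sqrt k+k(np-1)_+\big)\big(N^{-1/2}+a\log(2/a)\big).
\end{equation}
For every set $X$ determined by $w$ and every $r\ge1$,
\begin{equation}\label{eq:rho3}
D(X)=\OP\Big(r\eps^2\sum_{u\in X}\rho_u^{-1}+r^{-1/4}N+\sqrt N\Big).
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:apriori} with $S=\emptyset$ and $|W|=\lceil\sqrt N/\eps\rceil$. Let $n_u(r)$ count the $v\ne u$ with $R(u,v)\le r$. If $W$ contains one of them, then $Y\ge1/r$. Therefore
\begin{equation}\label{eq:nu}
\E\min\{1,n_u(r)\sqrt N/(\eps n)\}\le C\eps\log(2r),\qquad\E[Y\wedge1\mid w]\ge c/\rho_u .
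\end{equation}
The first bound gives $\E\log^{-3/2}(2\rho_u)\le C\eps$, and hence \eqref{eq:rho1}. The second gives \eqref{eq:rho2}.

By \eqref{eq:J}, $\E[J_{uv}\mid w]\le C\beta^{-1}(1\vee R(u,v))^{-2/3}+Ce^{-\beta/2}$. For a given $u$, fewer than $\eps n/\sqrt N$ vertices $v\ne u$ have $1\vee R(u,v)<\rho_u$. By \eqref{eq:nu} and a dyadic sum over $R(u,v)$, all such pairs contribute $O(\sqrt N)$ to $\E D(V)$. The diagonal contributes $O(\eps)$. The remaining pairs satisfy $1\vee R(u,v)\ge\rho_u\vee\rho_v$. They contribute at most $C\beta^{-1}\sum_{u\in X}\rho_u^{-1/3}\sum_v\rho_v^{-1/3}+o(1)$ to $\E[D(X)\mid w]$. By \eqref{eq:rho1}, the second sum is $\OP(\eps n)$, and the first is at most $r\sum_{u\in X}\rho_u^{-1}+\OP(\eps n)r^{-1/4}$.
\end{proof}

\subsection{Resistances between large clusters}

Seen from finitely many typical vertices of large clusters, the network looks like a star.

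\begin{lemma}\label{L:star}
Let $a,b$ be independent uniform vertices of $\cL_1$, and let
\[
g(u)=\tfrac12\big(R(u,a)+R(u,b)-R(a,b)\big)\ge0 .
\]
Fix $\delta$, and let $u,v$ be independent uniform vertices of $\cL_\delta$. Then $R(u,v)$ and $g(u)$ are tight, and $R(u,v)=g(u)+g(v)+\oP(1)$.
\end{lemma}

\begin{proof}
Let $R_B$ be the resistance inside a cluster $B$. An open edge has mean resistance $O(\eps)$. Summing over paths gives $\E\sum_B\sum_{y,y'\in B}R_B(y,y')\le Cn/\eps$. We can thus choose centers $o_B\in B$ with $\sum_{B\subset\cL_\delta}\sum_{y\in B}R_B(y,o_B)=\OP(\eps n)$.

Fix $\zeta>0$. If $K$ is large, then with probability at least $1-\zeta$ the \emph{pieces} $\{y\in B:R_B(y,o_B)\le K\}$, $B\subset\cL_\delta$, cover all but $\zeta\eps n$ vertices of $\cL_\delta$. There are $O(N)$ pieces. By Cauchy--Schwarz, any $k$ of them have total size $\OP(\eps n)\sqrt{k/N}$.

Call an edge between two pieces a \emph{link} if its resistance is at most $K'$. There are $\OP(N)$ links. Given $\cG$, two disjoint unions of pieces with at least $\zeta\eps n$ vertices each have no link between them with probability at most $\exp(-\zeta^2N\log K')$. There are $e^{O(N)}$ such pairs. So for a large constant $K'$, w.h.p.\ all of them are linked.

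This has the following consequence for any real function $\varphi$ on $V$. Suppose that, after discarding pieces of total size at most $\zeta\eps n$, we have $|\varphi(o_B)-\varphi(o_{B'})|\le t$ for all linked pieces. Then the values $\varphi(o_B)$ lie in an interval of length $t$, except for pieces of total size $4\zeta\eps n$. Indeed, the lowest and the highest remaining pieces, of total size $\zeta\eps n$ each, are linked.

First take $\varphi=\operatorname{Re}x$. Linked centers are within resistance $2K+K'$, so only $\OP(N/t^2)$ links violate the hypothesis. Taking $t$ large shows that $\operatorname{Re}(x_u-x_v)$ is tight. Its conditional law is Gaussian with variance $R(u,v)/2$, so $R(u,v)$ is tight.

Next let $\varphi$ be the potential of the unit current from $u$ to $v$, whose energy is $R(u,v)$. Discard every piece whose cluster, or one of whose links, carries energy above a small constant $t'$. These are $\OP(1)$ pieces. On each remaining piece $|\varphi-\varphi(o_B)|\le\sqrt{Kt'}$, and across each remaining link $\varphi$ changes by at most $\sqrt{K't'}$. For further independent uniform vertices $u',v'$ of $\cL_\delta$, we conclude that
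\[
R(u,v')+R(v,u')-R(u,u')-R(v,v')=2\big(\varphi(u')-\varphi(v')\big)=\oP(1).
\]
Since $|\cL_1|\asymp|\cL_\delta|$, these conclusions also hold when some of the vertices are drawn from $\cL_1$. Thus $R(u,v)+R(a,b)$ is within $\oP(1)$ of both $R(u,a)+R(v,b)$ and $R(u,b)+R(v,a)$. Average these two relations.
\end{proof}

\subsection{Proof of Proposition \ref{P:field}(a)--(c)}

By \eqref{eq:rho1} and \eqref{eq:rho3}, $D(V)=\OP(N)$. For $y\in\mathbb C$ we have $1+|x_u-x_v|^2\le2(1+|x_u-y|^2)(1+|x_v-y|^2)$. Sum the reciprocals over $u,v\in X$ and use \eqref{eq:J}. This gives
\begin{equation}\label{eq:sup}
\sup_{y\in\mathbb C}\sum_{u\in X}J(|y-x_u|^2)\le C\eps^2\sqrt{D(X)/N}+Cne^{-\beta/2},
\end{equation}
which proves (a). By \eqref{eq:rho2}, and by \eqref{eq:rho3} with $r=\delta^{-2/5}$,
\begin{equation}\label{eq:small}
\sum_{u\notin\cL_\delta}\rho_u^{-1}=\OP(\sqrt\delta\,\eps n),\qquad D(V\setminus\cL_\delta)=\OP(\delta^{1/10}N+\sqrt N).
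\end{equation}
By Lemma \ref{L:star}, $x_v$ is tight when $v$ is uniform in $\cL_\delta$. With (a) and \eqref{eq:small}, this proves (b).

For (c), choose $p$ with $e^{-\beta(p-p_-)}=N^{-\gamma}$, so that $np-1\asymp\eps\log N$. By (R4), w.h.p.\ $\cC(p)$ has diameter $O(\eps^{-1}\log N)$ and the other $p$-clusters have size $o(\eps^{-2})$. In particular $\cL_1\subset\cC(p)$. Now \eqref{eq:rho2} with $k=\eps^{-2}$, and \eqref{eq:rho3} with $r=N^{\gamma/2}$, give $D(V\setminus\cC(p))=\OP(N^{1-\gamma/8})$.

Given the graph $G_p$, the resistances of its edges divided by $N^\gamma$ are i.i.d.\ in $[0,1]$ with mean at most $\eps$. By an exponential moment bound along a geodesic, two given vertices of $\cC(p)$ have $R(u,v)>N^\gamma\log^2N$ with probability at most $e^{C\log N-\log^2N}$. They therefore have $|x_u-x_v|>N^\gamma/2$ with probability at most $N^{-10}$. Let $u$ be the least vertex of $\cC(p)$. Since $|\cC(p)|=\OP(\eps n\log N)$, w.h.p.\ at most $N^{-4}\eps n$ vertices $v\in\cC(p)$ are exceptional in this sense, and $o$ is not one of them. With (a), this proves (c). \qed

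\section{The scaling constant}\label{S:constant}

It remains to prove Proposition \ref{P:field}(d). We remove a sample of clusters, replace the rest of the network by a star, and derive a fixed point equation.

\subsection{A sample of clusters}

Fix a small $\delta>0$, and let $M=\delta^{-1/10}$ and $m=\lceil M/\eps\rceil$. Take $2m$ independent uniform vertices $v_1,\dots,v_m,v_1',\dots,v_m'$. Let $B_i$ be the cluster of $v_i$, and let $S=\bigcup_iB_i$ and $W=\{v_1',\dots,v_m'\}$. Since $|S|=\OP(M\eps^{-2})$, w.h.p.\ the $B_i$ are distinct and miss $W$.

Let $\mathsf B$ be the Galton--Watson tree in which the resistances from a vertex to its children form a Poisson process of intensity $\eps\,dr/r$ on $[r_0,1]$. Its offspring mean is $1-\eps$. Suppose that earlier clusters have used up $j$ vertices. By Cayley's formula, the next cluster is a tree with $k$ vertices with probability
\[
\P(|\mathsf B|=k)\exp O\big((j+k)(1+\eps k)/n+k(j+k)^2/n^2\big).
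\]
For $j,k=O(\eps^{-2})$ the errors sum to $O(\eps/N)$ per cluster. Given its size, the weighted tree has the same law in both models. We may thus couple the $B_i$ so that w.h.p.\ they are i.i.d.\ copies of $\mathsf B$.

Let $G'$ be the network on $V\setminus S$. Given $S$, it is our model on $n'=n-|S|$ vertices, and $1-n'p_-\sim\eps$. The proofs of Section \ref{S:resistance} apply to it unchanged. Let $g'$ be its function from Lemma \ref{L:star}.

Call an edge $vu$ with $v\in S$ and $u\notin S$ a \emph{leg}. It is \emph{near} if $w_{vu}\ge\delta$ and $u\in\cL_\delta$, and \emph{far} otherwise. The \emph{observed} vertices are those of $S\cup(W\cap\cL_\delta)$. Define a network $\widetilde G$, with resistances $\widetilde R$, on the observed vertices and a hub $*$. It consists of:
\begin{itemize}
\item the clusters $B_i$;
\item an edge $v*$ of resistance $1/w_{vu}+g'(u)+\delta$ for each near leg $vu$;
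\item an edge $u*$ of resistance $g'(u)+\delta$ for each $u\in W\cap\cL_\delta$.
\end{itemize}

\begin{lemma}\label{L:compare}
W.h.p., every flow in $\widetilde G$ between observed vertices can be replaced by a flow in $G$ with the same sources and sinks and no larger energy. Moreover, there is $\Gamma=\OP(\delta^{1/15})+\oP(1)$ such that for all distinct observed $y,y'$,
\[
1/R(y,y')\le1/(\widetilde R(y,y')-\Gamma)_++\Gamma .
\]
\end{lemma}

\begin{proof}
The outer endpoints of the near legs and the points of $W\cap\cL_\delta$ form $k=\OP(M\delta^{-1/2}\log(1/\delta))$ vertices $u_i$. Up to an error $o(1)$ in total variation, they are independent and uniform in $\cL_\delta\setminus S$. Consider currents $\iota_i$ entering $G'$ at $u_i$, with $\sum\iota_i=0$. By Lemma \ref{L:star}, their least energy in $G'$ is
\[
-\tfrac12\sum_{i,j}\iota_i\iota_jR_{G'}(u_i,u_j)=\sum_ig'(u_i)\iota_i^2+\oP(1)\sum_i\iota_i^2 .
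\]
This proves the first claim. Let $R^{\rm near}$ be the resistance in $G$ after deleting the far legs and the closed edges inside $S$. A unit current has $|\iota_i|\le1$, so the same display gives $\widetilde R\le R^{\rm near}+2\delta k$.

It remains to compare $1/R$ with $1/R^{\rm near}$. Let $\varphi$ be the optimal potential for $1/R^{\rm near}(y,y')$, with values in $[0,1]$. The closed edges inside $S$ have total conductance $\OP(|S|^2/\beta)=\oP(1)$. Detach each leg from $S$, so that it ends in a new vertex, its tip. Reduce $G'$ and the legs to an equivalent network on the tips and $W$. In this network, the total conductance at the tip of $e=vu$ is at most $w_e\wedge Y_e$, where $Y_e=\mathsf C_{G-e}(u,S\cup W)$.

Give near tips the value $\varphi(v)$ and far tips the value $\varphi(u)$. The energy in the reduced network is then at most the energy of $\varphi$ on $G'$ and the near legs. Changing the far tips to $\varphi(v)$ gives an admissible potential for $G$, at an extra cost of at most $\sum_{e\text{ far}}w_e\wedge Y_e$. Legs that end in $W$ contribute $\oP(1)$. For the others, $w_e$ is independent of $Y_e$ and $G'$. With $Y$ as in Lemma \ref{L:apriori}, their mean contribution given $S$ is at most
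\[
C|S|\eps\Big(\int_0^\delta\E[w\wedge Y]\frac{dw}w+\E\big[(Y\wedge1)^{1/2};u\notin\cL_\delta\big]\Big)\le C|S|\eps^2\delta^{1/6}.
\]
Here we used \eqref{eq:AP1}, \eqref{eq:AP2} and H\"older's inequality $\E[y^{1/2};A]\le\E[y;A]^{1/3}\E[y^{1/4}]^{2/3}$.
\end{proof}

From now on $\delta=\delta(n)\to0$, so slowly that the estimates proved for fixed $\delta$ remain valid. Then $M\to\infty$. We use $\delta_0$ for a fixed positive number.

Let $\tilde x$ be the complex free field of $\widetilde G$ with $\tilde x_*=0$. We put $\tilde x=\infty$ on clusters that are not joined to the hub. Variances of the free field are least energies of flows. By Lemma \ref{L:compare}, the covariance matrix of the increments of $\tilde x$ thus dominates that of $x$. We can therefore couple the fields so that $(\tilde x_y-\tilde x_{y'})-(x_y-x_{y'})$ has variance $\widetilde R(y,y')-R(y,y')$. This is $\oP(1)$ whenever $R(y,y')$ is tight. Take for $y'$ the first $v_i'$ in $\cL_1$, and let $z=x_{y'}-\tilde x_{y'}$. By Lemma \ref{L:star},
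\begin{equation}\label{eq:close}
x_y-z-\tilde x_y=\oP(1)
\end{equation}
if $i$ is a uniform index with $v_i\in\cL_{\delta_0}$, and $y$ is either $v_i$ or a uniform vertex of $B_i$.

Define
\[
f(s)=\frac1n\sum_{u\in\cL_\delta\setminus S}\big(1-e^{-s/(g'(u)+\delta)}\big),\qquad\phi_+=\eps\int_1^{1/\delta}P_rf\,\frac{dr}r .
\]
At a cost $o(1)$ in total variation, we may replace the near legs by a Poisson process. The total conductances $c_v$ from the vertices $v\in S$ to the hub are then conditionally i.i.d., with $\E e^{-sc_v}=e^{-\phi_+(s)}$. Write $\widetilde\E$ for the expectation, given $\phi_+$, over one tree $\mathsf B$ with such conductances and over its free field. Let $\tilde C$ be the effective conductance from the root $\varnothing$ to the hub, and set $\tilde f(s)=1-\widetilde\E e^{-s\tilde C}=1-e^{-\phi(s)}$. Decomposing at the root gives
\begin{equation}\label{eq:rde}
\phi=\phi_++\eps\int_{r_0}^1P_r\tilde f\,\frac{dr}r .
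\end{equation}

We use two laws of large numbers. First, let $\Phi$ be a bounded function on $V$ that does not depend on the sample and vanishes off $\cL_{\delta_0}$. Chebyshev's inequality gives
\begin{equation}\label{eq:lln1}
\frac1M\sum_{i\le m}\Phi(v_i)=\frac1{\eps n}\sum_v\Phi(v)+\oP(1),
\end{equation}
and the same holds for the $v_i'$. Second, let $\Phi$ be a bounded function of a rooted tree and its field. Assume that it vanishes on trees with fewer than $\delta_0\eps^{-2}$ vertices. It may depend on $\phi_+$. Then
\begin{equation}\label{eq:lln2}
\frac1M\sum_{i\le m}\Phi(B_i,\tilde x)=\eps^{-1}\widetilde\E\Phi+\oP(1).
\end{equation}
Some care is needed here, because the law of $\phi_+$ depends on the trees through $|S|$. Split the sample into two halves. For fixed $\phi_+$, Bernstein's inequality bounds the probability of a given deviation in one half by $Ce^{-cM}$. By the formula for the total progeny, the other half has a given total size $j\ge\eps^{-2}$ with probability at most $Cmj^{-3/2}\le CM\eps^2$. W.h.p.\ both halves have size at least $\eps^{-2}$, and $|S|\le M^2\eps^{-2}$. Summing over the values of $|S|$ gives the bound $CM^3e^{-cM}+o(1)$, which proves \eqref{eq:lln2}.

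\subsection{The fixed point equation}

Let
\[
\cA\psi=\int_0^\infty\big(P_r\psi-\psi\mathbf 1_{r<1}\big)\frac{dr}r .
\]

\begin{lemma}\label{L:solve}
Consider nonzero concave increasing functions on $[0,\infty)$ with $\psi(0)=0$, a Lipschitz derivative, and $\psi(s)=O(\log^{3/2}s)$ at infinity. In this class, the only solution of
\begin{equation}\label{eq:limit}
\cA\psi=\psi+\tfrac12\psi^2
\end{equation}
is $\psi_*(s)=2\log(1+\theta s)$.
\end{lemma}

\begin{proof}
Let $\psi_0(s)=\log(1+s)=\int_0^\infty(1-e^{-sc})e^{-c}\,dc/c$. Substitute $u=c/(1+rc)$ and $v=c-u$, so that $\frac{dc}c\frac{dr}r=\frac{du}u\frac{dv}v$. This gives
\[
\int_a^\infty P_r\psi_0(s)\frac{dr}r=\int_0^{1/a}(1-e^{-su})\frac{e^{-u}}u\int_{au^2/(1-au)}^\infty\frac{e^{-v}}v\,dv\,du .
\]
As $a\to0$, the inner integral is $\log(1/a)-2\log u-\gamma_E+o(1)$. Hence
\[
\cA\psi_0(s)=\int_0^\infty(1-e^{-su})\frac{e^{-u}}u(-2\log u-\gamma_E)\,du=\psi_0(s)^2+\gamma_E\psi_0(s),
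\]
as one checks by differentiating in $s$. Replacing $\psi_0(s)$ by $\psi_0(\theta s)$ changes $\gamma_E$ into $\gamma_E-\log\theta=1$. So $\psi_*$ solves \eqref{eq:limit}.

Now let $\psi$ be any solution in the class. Concavity gives $|P_r\psi(s)-\psi(s)|\le\psi(s)\sqrt{2r/s}$. So for large $s$,
\[
\tfrac12\psi(s)^2=\psi(s)\big(\log s+O(1)\big)+\int_s^\infty P_r\psi(s)\frac{dr}r .
\]
The integral is nonnegative, and is $O(\log^{3/2}s)$ by \eqref{eq:Pr}. Therefore $\psi(s)\sim2\log s$.

Suppose that two solutions satisfy $\Theta=\sup\psi_1/\psi_2>1$. Then $\chi=\Theta\psi_2-\psi_1$ is nonnegative, is positive for large $s$, and satisfies
\[
\cA\chi=\chi+\tfrac12(\Theta\psi_2^2-\psi_1^2).
\]
At a zero $s>0$ of $\chi$, the left side is positive and the right side is negative. So the supremum is approached at $0$, which means that $\chi'(0)=0$. Then $\chi(s)=O(s^2)$, and the right side is $O(s^2)$ as $s\to0$. On the left, $P_r\chi(s)-\chi(s)\ge-C\min\{s^2,rs\}$ for $r<1$, while $P_r\chi(s)\ge cs$ for $1\le r\le2$. Hence $\cA\chi(s)\ge cs-Cs^2\log(1/s)$, a contradiction.
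\end{proof}

\begin{lemma}\label{L:converge}
The functions $f/\eps$, $\tilde f/\eps$ and $\phi/\eps$ converge to $\psi_*$ in probability, locally uniformly. Uniformly in $s$,
\begin{equation}\label{eq:dom}
\phi_+(s)\le\OP(\eps^2)\,(s\wedge s^{2/5}),\qquad\phi(s)\le\OP(\eps)\,(s\wedge s^{2/5}).
\end{equation}
Moreover,
\begin{equation}\label{eq:modelsmall}
\widetilde\E\big[\tilde C^{1/2};|\mathsf B|<\delta_0\eps^{-2}\big]=\OP(\sqrt{\delta_0}\,\eps).
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:star} to $G'$. All but $\oP(\eps n)$ vertices $u\in\cL_\delta\setminus S$ are within resistance $g'(u)+\OP(1)$ of a quarter of $\cL_1$. In $G'$ they therefore have $\rho_u\le g'(u)+\OP(1)$. By \eqref{eq:rho1}, $f(s)\le\OP(\eps)\log^{3/2}(2+s)$ for all $s$. By \eqref{eq:small}, for fixed $s$ the vertices outside $\cL_{\delta_0}$ contribute $\OP(\sqrt{\delta_0}\,\eps)+\oP(\eps)$ to $f(s)$. Tightness of $g'$ on $\cL_1$ gives $\eps/f(1)=\OP(1)$.

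The bound on $\phi_+$ now follows from \eqref{eq:Pr}. We have $\tilde C\le\sum_{v\in\mathsf B}c_v$ and $\E|\mathsf B|=1/\eps$, so $\tilde f\le\phi_+/\eps$. By \eqref{eq:rde}, $\phi\le\phi_++\tilde f$. This proves \eqref{eq:dom}. Also $\widetilde\E c_v^{1/2}\le C\int\phi_+(s)s^{-3/2}ds=\OP(\eps^2)$, which gives \eqref{eq:modelsmall}. Each edge from $S$ to the hub has conductance at most $1$, so $|\phi_+''|\le\phi_+'(0)$. Hence
\[
\sup|\tilde f''|=\widetilde\E\tilde C^2\le\E|\mathsf B|\,\phi_+'(0)+\E|\mathsf B|^2\,\phi_+'(0)^2=\OP(\eps).
\]

Next we show that $\tilde f(s)-f(s)=\oP(\eps)$. Take typical $u,v$ among the $2m$ sampled vertices that lie in $\cL_{\delta_0}$. By Lemmas \ref{L:star} and \ref{L:compare}, $R(u,v)$ is within $\oP(1)$ of both $g(u)+g(v)$ and $\widetilde R(u,*)+\widetilde R(v,*)$. Using three such vertices, we get $g(u)=\widetilde R(u,*)+\oP(1)$. Now evaluate
\[
\frac1n\sum_{u\in\cL_{\delta_0}}\big(1-e^{-s/g(u)}\big)
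\]
in two ways, up to errors $\oP(\eps)$. Using the $v_i$ with \eqref{eq:lln1} and \eqref{eq:lln2}, it equals $\widetilde\E[1-e^{-s\tilde C};|\mathsf B|\ge\delta_0\eps^{-2}]$. Using the $v_i'$, which are independent of $G'$, it equals the contribution of $\cL_{\delta_0}$ to $f(s)$. Letting $\delta_0\to0$ proves the claim.

The functions $\tilde f/\eps$ are thus tight. Every subsequential limit $\psi$ lies almost surely in the class of Lemma \ref{L:solve}, and is also the limit of $f/\eps$ and $\phi/\eps$. Since $\eps\log(1/r_0)=1-\eps$, equation \eqref{eq:rde} reads
\[
\phi-\tilde f+\eps\tilde f=\eps\int_{r_0}^1(P_r\tilde f-\tilde f)\frac{dr}r+\eps\int_1^{1/\delta}P_rf\,\frac{dr}r .
\]
Divide by $\eps^2$ and use $\phi-\tilde f=\phi^2/2+O(\phi^3)$. The two integrands are dominated by means of $|P_r\tilde f(s)-\tilde f(s)|\le rs\sup|\tilde f''|$ and \eqref{eq:Pr}. In the limit we obtain \eqref{eq:limit}, so $\psi=\psi_*$.
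\end{proof}

\subsection{Proof of Proposition \ref{P:field}(d)}

\emph{Step 1: the rates $D_v$.} We claim that
\begin{equation}\label{eq:Dlimit}
\sup_{y\in\mathbb C}\Big|\sum_uJ(|y+z-x_u|^2)-\phi_+'(|y|^2)\Big|=\oP(\eps^2).
\end{equation}
By \eqref{eq:lln1}, \eqref{eq:close} and \eqref{eq:lln2}, the measure $(\eps n)^{-1}\sum_{u\in\cL_{\delta_0}}\delta_{x_u-z}$ is asymptotically equal to $\eps^{-1}$ times the law of $\tilde x_\varnothing$ on $\{|\mathsf B|\ge\delta_0\eps^{-2}\}$. These measures are tight by Lemma \ref{L:star}, so this holds in the bounded Lipschitz distance. As $\delta_0\to0$, small clusters are negligible uniformly in $y$. In $G$ this follows from \eqref{eq:sup} and \eqref{eq:small}. For $\mathsf B$ it follows from \eqref{eq:modelsmall}, because $\tilde x_\varnothing$ is Gaussian with variance $1/\tilde C$. By \eqref{eq:J}, the sum in \eqref{eq:Dlimit} is therefore within $\oP(\eps^2)$ of
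\[
\eps\int_0^1\widetilde\E e^{-w|y-\tilde x_\varnothing|^2}dw=\eps\int_1^\infty(P_r\tilde f)'(|y|^2)\frac{dr}r .
\]
Both $\eps^{-1}\int_1^\infty P_r\tilde f\,dr/r$ and $\phi_+/\eps^2$ converge to $\int_1^\infty P_r\psi_*\,dr/r$. Their derivatives are uniformly Lipschitz, decreasing, and uniformly small at infinity. So the derivatives converge uniformly, and \eqref{eq:Dlimit} follows.

\emph{Step 2: reduction to $\mathsf B$.} If $D\le D'$, then \eqref{eq:Q} shows that $\Q_{B,D}\ge\frac{D_{v_0}D_{v_k}}{D'_{v_0}D'_{v_k}}\Q_{B,D'}$. The right side has mass at least $D'(B)-2\|D-D'\|_1$. Comparing through $D\vee D'$, we get $\|\Q_{B,D}-\Q_{B,D'}\|\le3\|D-D'\|_1$ for all $D,D'$. Thus $\Psi_1$ and $\Psi_2$ are Lipschitz in $\|\cdot\|_1$, with constants $3\ell(B)$ and $3(D(B)+D'(B))$.

Call $B$ \emph{regular} if $\delta_0\le\eps^2|B|\le1/\delta_0$ and $\eps\ell(B)\le1/\delta_0$. On regular clusters $\eps^{-j}\Psi_j/|B|=\OP(1)$. We have $\Psi_1\le\ell(B)D(B)$ and $\Psi_2\le D(B)^2$. So the other clusters contribute a fraction of $\eps^{j+1}n$ to $S_j$ that vanishes as $\delta_0\to0$. For large size or large $\ell$, this follows from Proposition \ref{P:field}(a), (R2) and Lemma \ref{L:paths}. For small size it then follows from \eqref{eq:small}. The same holds for $\mathsf B$ with the rates $\tilde D_v=\phi_+'(|\tilde x_v|^2)$, by \eqref{eq:dom} and \eqref{eq:modelsmall}.

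On regular clusters we apply \eqref{eq:lln1}. We then replace $D$ by $\tilde D$, using \eqref{eq:close}, \eqref{eq:Dlimit} and the Lipschitz bounds. Finally we apply \eqref{eq:lln2}. This gives
\begin{equation}\label{eq:reduce}
S_j=n\,\widetilde\E\big[\Psi_j(\mathsf B,\tilde D)/|\mathsf B|\big]+\oP(\eps^{j+1}n),\qquad j=1,2 .
\end{equation}

\emph{Step 3: an exact computation.} For a tree $B$ and $A\subset B$, let $\det_A$ be the principal minor of $L_B+\tilde D$ on $A$. If $\mathsf t$ is the path from $u$ to $v$, then $(L_B+\tilde D)^{-1}(u,v)=w(\mathsf t)\det_{B\setminus\mathsf t}/\det_B$, where $w(\mathsf t)=\prod_{e\in\mathsf t}w_e$. Likewise, a sojourn started at $y$ hits $\mathsf t$ with probability $w(\mathsf t')\det_{B\setminus(\mathsf t\cup\mathsf t')}/\det_{B\setminus\mathsf t}$, where $\mathsf t'$ is the path from $y$ to $\mathsf t$. Hence
\begin{equation}\label{eq:spider}
\Psi_j(B,\tilde D)=\sum_{v\in B}\ \sum_{\mathsf t}\tilde D_{y_0}\cdots\tilde D_{y_j}\,w(\mathsf t)\frac{\det_{B\setminus\mathsf t}}{\det_B}.
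\end{equation}
Here $\mathsf t$ runs over ordered $(j+1)$-tuples of paths that start at $v$ and are otherwise disjoint. The paths may have length zero, and $y_0,\dots,y_j$ are their endpoints. The root of $\mathsf B$ is uniform given the unrooted tree. So the expectation in \eqref{eq:reduce} is that of the term $v=\varnothing$.

Let $\mathcal E_B$ be the Dirichlet energy. The determinant is affine in each $c_v$. Given the weighted tree, $\tilde x$ therefore has density
\[
\widetilde\E\big[\pi^{-|B|}\det(L_B+c)\,e^{-\mathcal E_B(\tilde x)-\sum c_v|\tilde x_v|^2}\big]=\pi^{-|B|}\det\nolimits_B\,e^{-\mathcal E_B(\tilde x)-\sum\phi_+(|\tilde x_v|^2)},
\]
where the expectation is over $c$. The factor $\det_B$ cancels the denominator in \eqref{eq:spider}. By the Mecke formula, summing over $\mathsf t$ amounts to integrating each of its resistances against $\eps\,dr/r$ on $[r_0,1]$, with an independent copy of $\mathsf B$ attached to each vertex of $\mathsf t$. Use the same identity backwards for $\det_{B\setminus\mathsf t}$, and integrate out the Gaussian field off $\mathsf t$. This leaves the factor $\widetilde\E e^{-\tilde C|\tilde x_v|^2}=e^{-\phi(|\tilde x_v|^2)}$ at each $v\in\mathsf t$.

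Regard functions of $s=|y|^2$ as functions on $\mathbb C$. Each edge of $\mathsf t$ now contributes the convolution kernel
\[
\mathcal K(y)=\eps\int_{r_0}^1\frac1{\pi r}e^{-|y|^2/r}\,\frac{dr}r ,
\]
which has total mass $1-\eps$. Summed over its length, each of the $j+1$ paths contributes $\sum_{k\ge0}(\mathcal Ke^{-\phi})^k\phi_+'$, evaluated at $\tilde x_\varnothing$.

The derivative of $P_r\tilde f$ is the convolution of $\tilde f'$ with $(\pi r)^{-1}e^{-|y|^2/r}$, as one checks on exponentials. Differentiating \eqref{eq:rde} thus gives $\phi'=\phi_+'+\mathcal K(e^{-\phi}\phi')$. So the series equals $\phi'$, and
\[
\widetilde\E\big[\Psi_j(\mathsf B,\tilde D)/|\mathsf B|\big]=\int_0^\infty e^{-\phi(s)}\phi'(s)^{j+1}\,ds .
\]
By Lemma \ref{L:converge} and concavity, $\phi'/\eps\to\psi_*'$ and $\phi'(s)/\eps\le\OP(1)(1\wedge s^{-3/5})$. Since
\[
\int_0^\infty\psi_*'(s)^2ds=4\theta,\qquad\int_0^\infty\psi_*'(s)^3ds=4\theta^2,
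\]
dominated convergence and \eqref{eq:reduce} complete the proof. \qed

\end{document}
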